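# Recognizing p-compact groups by their fusion, and the simple fusion systems over infinite 2-toral groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which p-local compact groups are p-compact groups, solving a problem of Broto, Levi and Oliver. For $p=2$ we prove that every saturated fusion system over a discrete 2-toral group has a normal identity component, which comes from a connected 2-compact group. It follows that the simple fusion systems over infinite discrete 2-toral groups are exactly those of the centre-free simple compact Lie groups and of $DI(4)$.

## 1. Introduction

Let $\mathcal F$ be a saturated fusion system over a discrete $p$-toral group $S$ [BLO1]. Write $T\cong(\mathbb Z/p^\infty)^r$ for the maximal torus of $S$, $W=\mathrm{Aut}_{\mathcal F}(T)$ for the Weyl group, and $B\mathcal F$ for the $p$-completed classifying space. An element or subgroup of $S$ is **toral** if it is $\mathcal F$-conjugate into $T$.

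Broto, Levi and Oliver introduced their $\Omega$-resolutions [BLO3] in order to decide when $H_*(\Omega B\mathcal F;\mathbb F_p)$ is finite, that is, when $B\mathcal F$ classifies a $p$-compact group. They left this problem open. The best previous results known to me are the following.

- The answer is known for finite extensions of tori [BLO3, §5], using [CE] and [DW1].
- González [Go] constructed and classified identity components in rank one.
- González, Lozano and Ruiz [GLR] found, for odd $p$, simple systems that come from no $p$-compact group.
- Oliver and Ruiz [OR] classified the simple systems in which $S$ is infinite and has an abelian subgroup of index $p$, and decided which are $p$-compact. For $p=2$ these are $SO(3)$ and $PSU(3)$.

The classification of $p$-compact groups [AGMV, AG, Mø] takes finiteness of the loop space homology as its hypothesis, so it does not address the problem. We solve the problem with no restriction on $S$.

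Five reflection groups play a special role. Each has rank $p-1$ and contains $-1$:
$$W(G_2),\ G_{12}\ \ (p=3);\qquad G_{29},\ G_{31}\ \ (p=5);\qquad G_{34}\ \ (p=7).\tag{†}$$

**Theorem A.** *$B\mathcal F$ is the classifying space of a connected $p$-compact group if and only if:*

1. *every element of $S$ is toral;*
2. *$W$ is generated by (pseudo)reflections;*
3. *whenever $(W,T)=(W_1,T_1)\times(W_2,T_2)$ with $(W_1,T_1)$ in (†), and $x\in S$ induces an element of order $p$ of $W_1$, the group $C_T(x)\langle x\rangle$ is toral.*

Condition 3 is vacuous for $p=2$ and for $p\ge11$. It cannot be omitted, as $PU(3)\rtimes C_2$ shows for $p=3$. The universal cover of $B\mathcal F$ is $BO^p(\mathcal F)$ [Go, Appendix B]. So for arbitrary $\mathcal F$, the loop space homology is finite exactly when $O^p(\mathcal F)$ satisfies conditions 1–3.

**Theorem B.** *Let $p=2$. The toral elements form a subgroup $S_0$ of $S$. There is a normal subsystem $\mathcal F_0\trianglelefteq\mathcal F$ over $S_0$ isomorphic to the fusion system of $G\times DI(4)^s$, for some compact connected Lie group $G$ and some $s\geq 0$.*

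**Corollary C.** *The simple saturated fusion systems over infinite discrete 2-toral groups are exactly those of the centre-free simple compact connected Lie groups and that of $DI(4)$.*

This is the positive rank analogue of the conjecture that the Benson–Solomon systems are the only exotic simple fusion systems over finite 2-groups. For odd $p$ we do not list the simple systems, but we prove a rigidity theorem. Roots and their kernels are defined in §3.

**Theorem D.** *For odd $p$, a saturated fusion system over $S$ is determined by $N_{\mathcal F}(T)$, its set of roots, and their kernels.*

The main tool is an analysis of morphisms that keep as much of $T$ inside $T$ as possible (§4). It is modelled on the maximal intersection arguments of finite group theory. From the classification of $p$-compact groups we use only existence, so the proofs also give a new route to uniqueness, by way of [LL].

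## 2. Preliminaries

"Morphism" means morphism of $\mathcal F$, and "torus" means discrete $p$-torus. We write $X^\circ$ for the maximal torus of $X$ and $c_g$ for conjugation by $g$. The orders $|X|=(\operatorname{rk}X,|X/X^\circ|)$ are compared lexicographically. Put $\mathcal N=N_{\mathcal F}(T)$, the subsystem of morphisms $X\to S$ that extend to $XT$. Normal subsystems are as in [OR, Definition 1.4].

We use Alperin's fusion theorem [BLO1, 3.6] and the following standard facts.

**(F1)** $W$ is finite, and every morphism between subgroups of $T$ is the restriction of an element of $W$ [BLO1, 2.4].

**(F2)** For $X\le S$, some morphism $N_S(X)\to S$ sends $X$ to a fully normalized subgroup [BLO2, 1.7]. If $X$ is toral, this subgroup lies in $T$. Hence $XU$ is toral if $X$ is toral and $U$ is a torus centralizing $X$. In particular, a toral element centralizing $T$ lies in $T$.

**(F3)** Every morphism $X\to S$ extends to a subgroup $X^\bullet\ge X$, and the groups $X^\bullet$ fall into finitely many $S$-conjugacy classes [BLO1, §3].

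**(F4)** If $X<Y\le S$, then $X<N_Y(X)$. A subgroup of $\mathrm{Aut}_{\mathcal F}(X)$ acting trivially on the factors of a finite normal series is a $p$-group [BLO1, 1.7, 1.8].

**(F5)** $\mathcal F$ has a unique centric linking system $\mathcal L$ [LL]. Let $D$ be centric and fully normalized, and put $G_D=\mathrm{Aut}_{\mathcal L}(D)$. The linking system axioms give the following [BLO2, Appendix].

- $N_S(D)$ is a Sylow subgroup of $G_D$, and $G_D/Z(D)=\mathrm{Aut}_{\mathcal F}(D)$.
- For $D\le X\le N_S(D)$, the morphisms $X\to N_S(D)$ preserving $D$ are exactly the conjugations by elements of $G_D$.
- For centric $D'\le D$, restriction embeds $N_{G_D}(D')$ in $G_{D'}$, compatibly with elements of $S$.

Put $N=G_{C_S(T)}$. It maps onto $W$ by the extension axiom.

**(F6)** A $p$-compact group $Y$ has a saturated fusion system $\mathcal F_Y$, and $B\mathcal F\simeq BY$ if and only if $\mathcal F\cong\mathcal F_Y$ [BLO1, 7.4, 10.7; LL]. If $Y$ is connected, then $\mathcal F_Y$ satisfies conditions 1 and 2 of Theorem A [DW1]. Every $\mathbb Z_p$-root datum is realized by a connected $Y$ [AGMV, AG]. For odd $p$, a root datum is just a finite $\mathbb Z_p$-reflection group. For $p=2$, one can take $Y=G\times DI(4)^s$.

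We also use the list of $\mathbb Q_p$-reflection groups [CE], and Steinberg's theorem that the pointwise stabilizer of a subspace in a finite reflection group is generated by reflections [St].

Let $\mathcal O=\mathbb Z_p[\zeta]$, with $\zeta$ a primitive $p$th root of unity.

**Lemma 2.1.**

(a) *Let $b$ be an automorphism of a torus $\bar T$ with $b^p=1$ and with finite fixed group. Then $\bar T\cong(\mathbb Q_p(\zeta)/\mathcal O)^k$, with $b$ acting as $\zeta$. So $\bar T$ has rank $k(p-1)$, $b-1$ is onto, and the fixed group is $C_p^k$.*

(b) *A nontrivial finite $p$-group of automorphisms of a torus of rank $p-1$ has order $p$ and finite fixed group.*

(c) *An automorphism of $T$ of finite order that is trivial on a subgroup $C$ and on $T/C$ is trivial.*

(d) *Let $C\le Q$ be normal subgroups of a group $X$. An automorphism $\delta$ that is trivial on $Q$ and $X/C$ commutes with every automorphism that is trivial on $C$ and $X/Q$.*

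*Proof.* In (a), the image of $1+b+\dots+b^{p-1}$ is finite and divisible, hence zero. So $\bar T$ is a divisible $\mathcal O$-module. Part (b) holds because a nontrivial irreducible $\mathbb Q_p$-representation of a finite $p$-group has dimension at least $p-1$, with equality only if its image has order $p$. Part (c) is semisimplicity over $\mathbb Q_p$. For (d), note that $\delta(g)g^{-1}$ lies in $C$ and depends only on $gQ$. ∎

**Lemma 2.2.** *Let $C\le A\le P\cap T$ be normal in $P\le S$. Let $a\in A$ and $b\in P$ be central modulo $C$, and suppose $C_{T/C}(b)=A/C$ is finite. Then some $t\in T$ satisfies $tbt^{-1}\equiv ab \pmod C$, and every such $t$ satisfies $[t,P]\le A$.*

*Proof.* The map $1-b:T/A\to T/C$ is a $P$-equivariant isomorphism, and $aC$ is fixed by $P$. ∎

## 3. Roots

A **root** is a subgroup $R$ with $T<R\le S$ and $|R/T|=p$, such that $T_R=[T,R]$ has rank $p-1$ and some $x\in R\setminus T$ is toral. Its image in $W$ is denoted $W_R$.

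Put $U_R=C_T(x)^\circ$. Then $T=U_RT_R$, and Lemma 2.1 gives
$$|C_T(x):U_R|\cdot|U_R\cap T_R|=p.\tag{3.1}$$
Every element of $R\setminus T$ is $T_R$-conjugate into the toral group $U_R\langle x\rangle$. The **kernel** of $R$ is
$$C_R=\{t\in T:\langle t,x\rangle\text{ is toral}\}.$$
By (F2) and (3.1), it equals $U_R$ or $C_T(x)$, and $C_R\langle x\rangle$ is toral. It contains $x^p$ and is independent of $x\in R\setminus T$. Morphisms carry roots to roots and kernels to kernels.

Attached to $R$ and $x$ are the groups
$$C=C_R,\quad B=C\langle x\rangle,\quad P=N_S(B),\quad A=P\cap T,\quad Q=AB.\tag{3.2}$$
All choices of $B$ are $T_R$-conjugate, so $N_S(R)=TP$. The group $A/C=C_{T/C}(x)$ has order $p$; write $A=C\langle a\rangle$. Then $Q/C\cong C_p^2$ is central in $P/C$, and $Q$ is not toral.

A **Cayley transform** for $R$ is a morphism $P\to S$ sending $B$ into $T$. One exists by (F2).

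For $Q\le X\le P$, let $\Lambda(X)$ be the group of automorphisms of $X$ that normalize $Q$, are trivial on $C$ and $X/Q$, and have determinant 1 on $Q/C$. Put $\Lambda_{\mathcal F}(X)=\Lambda(X)\cap \mathrm{Aut}_{\mathcal F}(X)$. The next lemma generalizes part of the local structure found in [OR, §2].

**Lemma 3.1.** *$\Lambda_{\mathcal F}(P)\to SL(Q/C)$ is onto, and its kernel is a $p$-group.*

*Proof.* Lemma 2.2 gives an element $c_t$ inducing the transvection $x\mapsto ax$.

Let $\phi$ be a Cayley transform. Since $Q$ is not toral, $\phi(a)\notin T$. As $\phi(a)$ is toral, it acts nontrivially on $T$, and hence on $T/\phi(C)$. Its fixed group there has order $p$, so equals $\phi(B)/\phi(C)$. Lemma 2.2, applied to $\phi(P)$, gives an element $\phi^{-1}c_{t'}\phi$ inducing $a\mapsto xa$.

These two transvections generate $SL_2(p)$. The kernel is a $p$-group by (F4). ∎

**Lemma 3.2.** *Suppose $y\in N_S(R)$ acts nontrivially on $T/C$. For every $j$, some morphism on $C\langle y\rangle$ fixes $C$ pointwise and sends $y$ into $yx^jT$.*

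*Proof.* The map $y-1$ is onto on $T/C$. So after conjugating by $T$ we may assume $y\in P$, and then $y$ is $T$-conjugate into $ya^iC$ for every $i$. Apply some $\lambda\in\Lambda_{\mathcal F}(P)$ with $\lambda(a)\in xC$. The result lies in $\lambda(y)x^iC$, and $\lambda(y)\in yQ$. ∎

**Corollary 3.3.**

(a) *A root $R$ is determined by $W_R$. If $R,R'$ are roots and $wW_Rw^{-1}=W_{R'}$ with $w\in W$, then $w(C_R)=C_{R'}$.*

(b) *Let $R_i=T\langle b_i\rangle$, $1\le i\le k$, be roots that commute modulo $T$, with $[T_{R_i},R_j]=1$ for $i\ne j$. Then $(\bigcap_i C_{R_i})\langle b_1\cdots b_k\rangle$ is toral.*

*Proof.* (a) Suppose first that $R'$ normalizes $R$ and $W_{R'}=W_R$. Choose $y\in R'$ acting on $T$ as $x$ does. By Lemma 3.2, $yx^{-1}T$ contains a toral element. This element centralizes $T$, so it lies in $T$, and $R'=R$.

In general, the roots with image $W_R$ generate a group that permutes them through a finite $p$-group. By the first case, $R$ fixes only itself. So the orbit of $R$ has $p$-power length congruent to 1 modulo $p$. Thus all these roots normalize $R$, and so equal $R$.

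For the second statement, $w$ extends to $R$ by the extension axiom, and the image of $R$ must be $R'$.

(b) By Lemma 3.2, any element of $b_i\cdots b_kT$ can be moved into $b_{i+1}\cdots b_kT$ while fixing $C_{R_i}$. Apply this for $i=1,\dots,k$. ∎

Call a subgroup of $T$ **regular** if none of its $W$-conjugates lies in the kernel of a root.

**Lemma 3.4.** *Let $R_1,\dots,R_k$ be roots with $[T_{R_i},R_j]=1$ for $i\neq j$, and let $C\le\bigcap_i C_{R_i}$. Suppose $T/C$ is the direct product of the images $\bar T_i$ of the $T_{R_i}$. Define $A$ by $A/C=\prod_i C_{\bar T_i}(R_i)$. If $A\not\le C_{R_i}$ for each $i$, then $A$ is regular. In particular, the group $A$ of (3.2) is regular.*

*Proof.* Let $\Gamma\le W$ consist of the elements acting trivially on $C$ and on $A/C$. It acts faithfully on $T/C$ and contains $E=\prod_i W_{R_i}$.

The group $N_\Gamma(E)$ permutes the $\bar T_i$ and fixes a nontrivial element of each. So it normalizes each, and its $p$-subgroups have order at most $p^k$ by Lemma 2.1(b). Thus $E$ is a Sylow subgroup of $\Gamma$.

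Suppose $w(A)\le C_R$ for a root $R$. Then $w^{-1}W_Rw\le\Gamma$. After multiplying $w$ by an element of $\Gamma$, we have $w^{-1}W_Rw\le E$. Since $T_R$ has rank $p-1$, this subgroup is some $W_{R_i}$. Corollary 3.3(a) then gives $A\le C_{R_i}$, a contradiction. ∎

## 4. Critical morphisms and the comparison theorem

For a morphism $\phi:P\to S$, put $C_\phi=\{t\in P\cap T:\phi(t)\in T\}$. Write $\psi\succ\phi$ if, for some $w\in W$, either

- $C_\psi>w(C_\phi)$, or
- $C_\psi=w(C_\phi)$ and the domain of $\psi$ has larger order than that of $\phi$.

Let $\mathcal N\subseteq\mathcal E\subseteq\mathcal F$ be a fusion system over $S$, not necessarily saturated. Call $\phi$ **critical** if $\phi\notin\mathcal E$ but every $\psi\succ\phi$ lies in $\mathcal E$. By (F1), the inverse of a critical morphism is critical.

*If $\omega\notin\mathcal E$, there is a critical $\phi$ such that $C_\phi$ contains a $W$-conjugate of $C_\omega$.* To see this, maximize $(|C_\phi|,|P|)$ lexicographically among the morphisms outside $\mathcal E$ with this containment. A maximum exists by (F3), since $P^\circ\le C_\phi\le P$.

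**Proposition 4.1.** *Let $\phi:P\to S$ be critical. Put $A=P\cap T$, $B=\phi^{-1}(T)$ and $C=A\cap B$, and let bars denote images modulo $C$. Then $\bar A\cong\bar B\cong C_p^k$ for some $k\ge1$. There is a basis $\bar b_1,\dots,\bar b_k$ of $\bar B$, permuted transitively by $P$, such that, with $b=b_1\cdots b_k$:*

(a) *the groups $R_i=T\langle b_i\rangle$ are roots, and $C$, $A$ and the $R_i$ satisfy all hypotheses of Lemma 3.4;*

(b) *$N_S(C\langle b\rangle)=P$ and $C_{\bar T}(b)=\bar A$;*

(c) *no morphism $P\to S$ in $\mathcal E$ sends $C\langle b\rangle$ into $T$.*

*If $k=1$, then $C=C_{R_1}$ and $\phi$ is a Cayley transform.*

*Proof.* **Step 1: $C<A$ and $C<B$.** Since $\mathcal N\subseteq\mathcal E$, neither $P$ nor $\phi(P)$ contains $T$. Suppose $B=C$. The groups $\mathrm{Aut}_T(P)$ and $\phi^{-1}\mathrm{Aut}_T(\phi P)\phi$ act trivially on the factors of $1\le B\le A\le P$. So they generate a $p$-group.

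By the Sylow and extension axioms, there is $\psi:P\to S$ such that $\psi$ extends to $PN_T(P)$ and $\psi\phi^{-1}$ extends to $\phi(P)N_T(\phi P)$. The images of both extensions normalize $\psi(C)$, so by (F2) we may assume $\psi(C)\le T$. Both domains have larger order than $P$, by (F4). Hence both extensions lie in $\mathcal E$, and so does $\phi$, a contradiction. Thus $C<B$, and symmetrically $C<A$.

**Step 2.** The group $\bar P$ is finite. Let $b\in B$ be any element such that $\bar b$ has order $p$ and is central in $\bar P$.

If $\psi\in\mathcal E$ contradicted (c), then $\phi\psi^{-1}\succ\phi$, and so $\phi\in\mathcal E$. Thus (c) holds for $b$. By (F2), some morphism on $N_S(C\langle b\rangle)$ sends $C\langle b\rangle$ into $T$. If its domain were larger than $P$, it would lie in $\mathcal E$, contrary to (c). So $N_S(C\langle b\rangle)=P$, and (b) follows.

By Lemma 2.1(a), $\bar T\cong(\mathbb Q_p(\zeta)/\mathcal O)^k$ and $\bar A\cong C_p^k$, where $k(p-1)=\operatorname{rk}T-\operatorname{rk}P$. By symmetry, $\bar B\cong C_p^k$.

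**Step 3.** The group $B$ is toral and centralizes $C$. By (F2) and Lemma 2.1(c), $\bar B$ acts faithfully on $\bar T$. The action is $\mathcal O$-linear, so $\bar B$ is the full group of diagonal matrices of exponent $p$ in a suitable basis of $\mathbb Q_p(\zeta)^k$.

Let $\bar b_i$ have entry $\zeta$ in place $i$ and entry 1 elsewhere, so that $\bar b=\prod_i\bar b_i$. The group $P$ acts $\mathcal O$-linearly, so it permutes the $\bar b_i$. By Step 2, the product over any orbit has finite fixed group on $\bar T$. So there is only one orbit.

The $R_i$ are therefore roots, with $C\le C_{R_i}$ and $[T_{R_i},R_j]=1$ for $i\neq j$. Since $b_i-1$ kills $\bar A=\ker(b-1)$, we can write $b_i-1=\epsilon_i(b-1)$ with $\epsilon_i\in\mathrm{End}(\bar T)$. The $\epsilon_i$ are the coordinate projections. Hence $\bar T=\prod_i\bar T_i$.

Finally, suppose $A\le C_{R_i}$ for one $i$, and hence for all $i$. Then $A\langle b\rangle$ is toral by Corollary 3.3(b). It is normal in $P$, so some $\psi:P\to S$ sends it into $T$. As $C_\psi\ge A>C$, we have $\psi\in\mathcal E$, contrary to (c). This proves (a). If $k=1$, then $C\le C_{R_1}<A$, so $C=C_{R_1}$. ∎

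Taking $\mathcal E=\mathcal N$, and noting that $C\le C_{R_1}$, we obtain:

**Corollary 4.2.** *If $C_\omega$ is regular, then $\omega\in\mathcal N$.* ∎

**Theorem 4.3 (Comparison).** *Let $\mathcal F$ and $\mathcal F'$ be saturated fusion systems over $S\le S'$ with the same maximal torus. Assume that $N_{\mathcal F}(T)\subseteq\mathcal F'$. Assume also that each root of $\mathcal F$ has a Cayley transform lying in both systems, and has the same kernel in both. Then $\mathcal F\subseteq\mathcal F'$.*

*Proof.* Put $\mathcal E=\mathcal F\cap\mathcal F'$, and suppose $\phi:P\to S$ is critical. Use the notation of Proposition 4.1, and put $Q=AB$. By part (c) and the hypothesis on Cayley transforms, $k\geq2$.

The proposition applied to $\phi^{-1}$ gives a basis $\bar a_1,\dots,\bar a_k$ of $\bar A$ and roots $R_i'=T\langle\phi(a_i)\rangle$. Put $a=a_1\cdots a_k$, and let $P_1\ge Q$ be the stabilizer of $\bar a_1$ in $P$. By part (a) for $\phi^{-1}$, the $P$-module $\bar B$ is induced from $P_1$. Also $\phi(B)$ is regular for $\mathcal F'$, by Lemma 3.4 applied in $\mathcal F'$.

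*We first show that $\phi|_{P_1}\in\mathcal E$.* Let $\chi$ be a Cayley transform for $R_1'$ and $\phi(a_1)$. Its domain contains $\phi(P_1)$. Since $k\ge2$, we have $C_\chi\ge C_{R'_1}>\phi(C)$. Also $\chi\phi|_{P_1}$ sends $C\langle a_1\rangle$ into $T$. So both $\chi$ and $\chi\phi|_{P_1}$ lie in $\mathcal E$, which proves the claim.

Thus $B$ is toral in $\mathcal F'$, and there is $\phi'\in\mathrm{Hom}_{\mathcal F'}(P,S')$ with $\phi'(B)\le T$. By Corollary 4.2 in $\mathcal F'$, the restriction of $\phi'\phi^{-1}$ to $\phi(P_1)$ extends to an $\mathcal F'$-morphism $\omega$ on $\phi(P_1)T$.

Choose $t\in T$ with $c_t\phi(a)\equiv\phi(ba)$ modulo $\phi(C)$. Applying $\omega$ shows that Lemma 2.2 applies to $\phi'(P)$ and $\omega(t)$, as well as to $\phi(P)$ and $t$. We obtain
$$d=\phi^{-1}c_t\phi\in\mathrm{Aut}_{\mathcal F}(P),\qquad d'=\phi'^{-1}c_{\omega(t)}\phi'\in\mathrm{Aut}_{\mathcal F'}(P).$$
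Both are trivial on $B$ and on $P/B$, and they agree on $P_1$.

Put $\delta=d'd^{-1}$. The cocycle $f(g)=\delta(g)g^{-1}$ vanishes on $P_1$. It takes values in $C_B(A)$, because $\delta$ is trivial on the normal subgroup $Q$.

Now $A=C\prod_i(A\cap T_{R_i})$, and $b_j$ centralizes $C$ and each $T_{R_i}$ with $i\ne j$. By transitivity, either $C_B(A)=C$ or $Q$ is abelian.

- In the first case, $\delta$ is trivial on $\bar P$.
- In the second, Shapiro's lemma shows that $f$ is a coboundary modulo $C$. After composing $d'$ with conjugation by an element of $B$, the automorphism $\delta$ is trivial on $\bar P$ and still trivial on $Q$.

By Lemma 2.2, choose $u\in\mathrm{Aut}_T(P)$ with $u(\bar b)=\bar a\bar b$. By Lemma 2.1(d), $\delta$ commutes with $d$ and $u$. Hence
$$dud^{-1}=d'ud'^{-1}\in\mathcal E.$$
On $\langle\bar a,\bar b\rangle$, the elements $u$ and $dud^{-1}$ are transvections with distinct axes, so they generate $SL_2(p)$. Some element of $\mathrm{Aut}_{\mathcal E}(P)$ therefore sends $C\langle b\rangle$ into $A$. This contradicts Proposition 4.1(c). ∎

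## 5. Odd primes

Let $p$ be odd, let $R$ be a root, and use the notation (3.2). Choose an involution $\theta\in\Lambda_{\mathcal F}(P)$ acting as $-1$ on $Q/C$. It preserves the regular group $A$, so $\theta\in\mathcal N$ by Corollary 4.2. This has two consequences.

- $[B,\theta]$ is a complement to $T$ in $R$.
- An extension of $\theta$ to $PT$ gives an element $v_R\in W$ that fixes $C$, inverts $A/C$, and inverts $W_R$ by conjugation.

**Proof of Theorem D.** Let $\mathcal F'$ have the same data as $\mathcal F$. Then $\theta\in\mathcal F'$. By Lemma 3.1 and the Frattini argument, the centralizers of $\theta$ in $\Lambda_{\mathcal F}(P)$ and in $\Lambda_{\mathcal F'}(P)$ both map onto $SL_2(p)$.

Suppose $\delta\in\Lambda(P)$ commutes with $\theta$ and is trivial on $Q/C$. Then $q\mapsto\delta(q)q^{-1}$ is a $\theta$-equivariant homomorphism $Q/C\to C$, so it is trivial. For $g\in P$, the element $\delta(g)g^{-1}\in Q$ now depends only on $gQ$. It is therefore fixed by $\theta$, and lies in $C$. By Lemma 2.1(d), $\delta$ is central in $\Lambda(P)$.

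So the two centralizers have the same commutator subgroup. The commutator subgroup of $SL_2(p)$ is transitive on lines, also for $p=3$. Hence some element of both centralizers sends $B$ to $A$, and is a common Cayley transform. Apply Theorem 4.3 in both directions. ∎

The next lemma adapts Andersen's splitting theorem [An].

**Lemma 5.1.** *Under conditions 1 and 2 of Theorem A, $N\cong T\rtimes W$.*

*Proof.* By (F2), $C_S(T)=T$, so $N$ is an extension of $W$ by $T$. Write $W=W'\times W''$, where $W'$ is the product of the irreducible factors that are Weyl groups of root systems.

By [CE], each factor of $W''$ has order prime to $p$, or is $G(m,l,n)$ with $3\le m\mid p-1$, or is in (†). Each has a nontrivial normal $p'$-subgroup. Each has $H_1$ and $H_2$ of order prime to $p$: for $G(m,l,n)$ use the quotient $\Sigma_n$, and the groups (†) have cyclic Sylow $p$-subgroups.

Coprime action of $O_{p'}(W'')$ gives $T=T'\times T''$, where $W''$ acts trivially on $T'$ and $H^*(W;T'')=0$. Since $H^j(W'';T')=0$ for $j=1,2$, restriction $H^2(W;T)\to H^2(W';T)$ is injective. It remains to split $N$ over $W'$.

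Lift the simple reflections $\sigma_i$ of $W'$ to involutions $x_i$, and put $T_i=[T,\sigma_i]$. Let $m$ be the order of $\sigma_i\sigma_j$. The element $(x_ix_j)^m$ is inverted by $x_i$ and by $x_j$, so it lies in $T_i\cap T_j$. On $T_iT_j$, the determinant of $1-\sigma_i\sigma_j$ is $4,3,2,1$ for $m=2,3,4,6$ respectively. So $T_i\cap T_j=1$ unless $p=m=3$.

In that case $T\langle x_ix_j\rangle$ is conjugate to a root, so it splits over $T$. Hence the extension splits over $\langle\sigma_i,\sigma_j\rangle$, and some choice of involutions has $(x_ix_j)^3=1$. Changing the choice multiplies $x_ix_j$ by an element of $T_iT_j=[T,\sigma_i\sigma_j]$, which only conjugates it. So all the Coxeter relations hold. ∎

**Proof of Theorem A for odd $p$.**

*Necessity.* Let $\mathcal F=\mathcal F_Y$ with $Y$ connected. Only condition 3 needs proof. For $x$ as there, $R=T\langle x\rangle$ is a root with $U_R=T_2$. Put $Z=C_T(x)$, and suppose $Z\langle x\rangle$ is not toral. Then $C_R=T_2$ and $A=Z$.

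The product of $v_R$ with $-1\in W_1$ centralizes $Z$ and inverts $W_R$. So $W_R\le O^p(C_W(Z))$. The $p$-compact group $C_Y(Z)$ has maximal torus $T$ and Weyl group $C_W(Z)$, and its component group is a $p$-group quotient of this Weyl group [DW2]. Hence $x$ lies in its identity component, and is conjugate there into $T$. So $Z\langle x\rangle$ is toral, a contradiction.

*Sufficiency.* Choose a connected $Y$ realizing $(W,T)$. By Lemma 5.1 and (F5), we may identify the Sylow subgroups so that $N_{\mathcal F}(T)=N_{\mathcal F_Y}(T)$. By condition 1, the two systems have the same roots. By Theorem D, it remains to compare kernels.

Suppose a root $R$ has different kernels in the two systems. By (3.1), $T=U_R\times T_R$ and $C_T(R)=U_R\times\langle z\rangle$, with $z\in T_R$ of order $p$. The element $v_R$ fixes $z$ for one system and inverts $z$ for the other. The quotient of these two elements fixes $U_R$ and centralizes $W_R$. It acts on $T_R$ as a root of unity of $\mathcal O$ congruent to $-1$ modulo $\zeta-1$, that is, as some $-\zeta^j$.

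By Steinberg's theorem, $W_1=C_W(U_R)$ is therefore an irreducible reflection group of rank $p-1$ that has order divisible by $p$ and contains $-1$. By [CE], the only irreducible groups of this rank with order divisible by $p$ are $\Sigma_p$ and those in (†). Since $\Sigma_p$ has trivial centre, $W_1$ is in (†).

The irreducible groups of larger rank with order divisible by $p$ are Weyl groups or groups $G(m,l,n)$. None of them has a group from (†) as the pointwise stabilizer of a subspace. So $(W_1,T_R)$ is a direct factor of $(W,T)$. Condition 3 now says that both kernels equal $C_T(R)$, a contradiction. ∎

## 6. The prime 2

Let $p=2$. A root $R$ induces a reflection $\sigma$, which determines it. We index its data by $\sigma$. Let $\Sigma$ be the set of $W$-conjugates of these reflections, and put $W_0=\langle\Sigma\rangle$. A generating set of reflections meets every conjugacy class of reflections, so $\Sigma$ is the set of all reflections in $W_0$.

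The elements $h_\sigma$ and groups $K_\sigma$ below are fusion-theoretic versions of the markings of [DW3] and the root subgroups of [AG].

### 6.1. Rank one

Use the notation (3.2), choosing $a=a_\sigma$ in $T_\sigma\cong\mathbb Z/2^\infty$. Put $h=h_\sigma=a^2$. Then $C\cap T_\sigma=\langle h\rangle$ has order at most 2, and $C=U_\sigma\langle h\rangle$ by (3.1). If $h=1$, then $T=U_\sigma\times T_\sigma$.

Call $q\in R\setminus C$ with $q^2\in C$ **special** if some morphism on $C\langle q\rangle$ fixes $C$ and sends $q$ into $T_\sigma$. By Lemma 3.1, some morphism $B\to A$ fixes $C$. By (F1), a morphism $B\to T$ fixing $C$ is unique up to $C_W(C)=\langle\sigma\rangle$. So the special elements of $B$ are $x$ and $xh$, for some $x$ with $x^2=h$.

Conjugating by $T$, we see that the special elements of $R\setminus T$ form the coset $xT_\sigma$. We write $x_\sigma$ for any of them, and put
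$$K_\sigma=T_\sigma\langle x\rangle,\qquad Q_0=\langle a,x\rangle.$$
The group $Q_0$ is generated by the special elements of $Q$, so it is invariant under every $\Lambda_{\mathcal F}(X)$. It is quaternion of order 8 if $h\ne1$, and a four-group if $h=1$.

Choose $\theta\in\Lambda_{\mathcal F}(P)$ of order 3, and put $H=C_P(\theta)$. One of $\theta^{\pm1}$ is a Cayley transform.

**Lemma 6.1.** *We have $P=Q_0H$, $H\cap Q=C$ and $[H,K_\sigma]=1$. For $Q\le X\le P$, every element of order 3 in $\Lambda_{\mathcal F}(X)$ is $\theta^{\pm1}|_X$ composed with conjugation by an element of $Q_0$.*

*Proof.* Coprime action gives the first two statements. The action of $H$ on $Q_0$ is trivial on $Q_0/\langle h\rangle$ and commutes with $\theta$, so it is trivial.

If $h\ne1$, then $H=C_P(Q_0)$. It centralizes the element $a$ of order 4, and hence $T_\sigma$. The same argument shows that any element of order 3 in $\Lambda_{\mathcal F}(X)$ is trivial on $C_X(Q_0)$. This gives the last statement.

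Now let $h=1$, and let $\delta\in\Lambda_{\mathcal F}(X)$ be trivial on $Q/C$. It is trivial on $Q=C\times Q_0$, so it extends to $XT$ by Corollary 4.2. Hence, for $g\in X$, the elements $g$ and $\delta(g)$ act on $T_\sigma$ by the same sign, and $\delta(g)g^{-1}\in A$. Applying this to $\theta\delta\theta^{-1}$ gives $\delta(g)g^{-1}\in A\cap\theta^{-1}(A)=C$.

By Lemma 2.1(d), $\Lambda_{\mathcal F}(X)$ is a central extension of $SL_2(2)$ by a 2-group. So it has a unique subgroup of order 3. In particular, an element $t\in T_\sigma$ of order 4 normalizes $H$. If $g\in H$ inverted $T_\sigma$, then $a=[t,g]$ would lie in $H$, which is false. ∎

For $g\in C_P(T_\sigma)=\langle a\rangle H$, define $e_\sigma(g)\in\{0,1\}$ by $g\in a^{e_\sigma(g)}H$. If $h=1$, this is a homomorphism $C_S(K_\sigma)\to\mathbb Z/2$, independent of the choices made. It is preserved by morphisms defined on $R\langle g\rangle$, by Lemma 6.1 with $X=Q\langle g\rangle$.

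Thus, up to inversion and inner automorphisms, **$\theta$ is determined by $K_\sigma$ if $h_\sigma\ne1$, and by $K_\sigma$ and $e_\sigma$ if $h_\sigma=1$.**

**Lemma 6.2.** *Let $T\le D\le C_S(T)$ be centric and fully normalized. Every root lies in $N_S(D)\le G_D$. Two $G_D$-conjugates of roots that induce the same reflection are equal.*

*Proof.* By Corollary 3.3(a), $C_S(T)$ normalizes each root $R$. So $[R,C_S(T)]\le T$, and $R$ normalizes $D$.

Let $g\in C_{G_D}(T)$. Then $[R,g]$ lies in the subgroup of $G_D$ centralizing both $T$ and $D/T$. This is a normal 2-subgroup, so it lies in $S$. Thus $gRg^{-1}$ is a root, and it equals $R$.

Consequently, two conjugates of roots inducing the same reflection normalize each other. Their product is a 2-group. Conjugate it into $S$ and apply Corollary 3.3(a). ∎

So for every $\sigma\in\Sigma$ we have well-defined subgroups $K_\sigma\le R_\sigma\le N$. They are permuted by $N$ in the same way as the reflections are.

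### 6.2. Rank two

**Lemma 6.3.** *Let $\sigma\ne\tau$ be commuting elements of $\Sigma$ with $R_\sigma,R_\tau\le S$, and put $U=C_T(\sigma,\tau)^\circ$. Then $e=e_\sigma(x_\tau)$ is defined, and:*

(a) *if no third element of $\Sigma$ fixes $U$, then $e=0$, and so $[K_\sigma,K_\tau]=1$;*

(b) *if a third element of $\Sigma$ fixes $U$ and $h_\sigma=1$, then $e=1$.*

*Proof.* The element $x_\tau$ centralizes $T_\sigma$, and $[x_\sigma,x_\tau]\in T_\sigma\cap T_\tau\le C_\sigma$. So $x_\tau\in C_{P_\sigma}(T_\sigma)$, and $e$ is defined. Put $g=a_\sigma^{-e}x_\tau\in H_\sigma$.

(a) Suppose $e=1$. Since $U\langle a_\sigma\rangle\le C_\tau$, the group $Z=U\langle g\rangle$ is conjugate to $U\langle a_\sigma^{-1}a_\tau\rangle$. The latter lies in neither $C_\sigma$ nor $C_\tau$, so it is regular.

Choose $\chi:N_S(Z)\to S$ with $\chi(Z)\le T$. Its domain contains $K_\sigma$. The automorphism $\chi\theta_\sigma\chi^{-1}$ of $\chi(ZQ_0)$ fixes the regular group $\chi(Z)$, so it lies in $\mathcal N$. But it sends $\chi(a_\sigma)\in T$ to an element inverting $\chi(T_\sigma)$. This is a contradiction.

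(b) Write $x_\sigma x_\tau=(x_\sigma a_\sigma^e)g$. Using $\theta_\sigma$ and conjugation by $Q_0$, we can move the first factor to $a_\sigma$ while fixing $H_\sigma$. We can then move $x_\tau$ to $a_\tau$ while fixing $C_\tau$. So, whatever the value of $h_\sigma$,
$$x_\sigma x_\tau\text{ is conjugate to }a_\sigma^{1-e}a_\tau\text{ by a morphism fixing }U.\tag{6.1}$$

Since $h_\sigma=1$, the reflection $\sigma$ lies in the kernel of $W\to\mathrm{Aut}(T[2])$, which is elementary abelian. Put $\Gamma=C_W(U)$. Then $C_\Gamma(\sigma)=\langle\sigma,\tau\rangle$, and every $\Gamma$-conjugate of $\sigma$ commutes with $\sigma$. So the third reflection $\sigma'$ interchanges $\sigma$ and $\tau$. It follows that $T=U\times T_\sigma\times T_\tau$, and $\Gamma\cong D_8$ acts on the last two factors by signed permutations.

After conjugating in $N$, assume the roots of all four reflections $\sigma,\tau,\sigma',\tau'$ of $\Gamma$ lie in $S$. In multiplicative coordinates on $T_\sigma\times T_\tau$, we have $(-1,-1)\in T_{\sigma'}\cap T_{\tau'}$. So we may take $a_{\sigma'}=(i,-i)$ and $a_{\tau'}=(i,i)$.

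By Lemma 6.2, $x_\sigma x_\tau\equiv(x_\sigma x_{\sigma'})^2\equiv x_{\sigma'}x_{\tau'}$ modulo $T$. These elements invert $T/U$, so they are $T$-conjugate modulo $U$. By (6.1) and (F1), $((-1)^{1-e},-1)$ is $\Gamma$-conjugate to $(i,i)$ or to $(-1,1)$. This forces $e=1$. ∎

### 6.3. Construction of $\mathcal F_0$

Let $N_0=\langle T,K_\sigma:\sigma\in\Sigma\rangle$, a normal subgroup of $N$.

**Lemma 6.4.** *$N_0$ is an extension of $W_0$ by $T$. Together with its subgroups $K_\sigma$, it is determined up to isomorphism by $(W_0,T,\{h_\sigma\})$.*

*Proof.* By [CE], $W_0$ is a product of Weyl groups and copies of $G_{24}$. By [Co],
$$G_{24}=\langle s,t,u\mid s^2,\ t^2,\ u^2,\ (st)^3,\ (su)^3,\ (tu)^4,\ (sts\cdot u)^4\rangle .$$
So $W_0$ is generated by reflections $\sigma_1,\dots,\sigma_n$ with linearly independent hyperplanes. Its relations are $\sigma_i^2=1$ and braid relations $\sigma\tau\sigma\cdots=\tau\sigma\tau\cdots$. Here $\sigma,\tau$ are conjugates of generators, and each side has $m\in\{2,3,4,6\}$ factors, where $m$ is the order of $\sigma\tau$. When $m=2$, no third reflection of $W_0$ fixes $C_T(\sigma,\tau)^\circ$.

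These braid relations hold for arbitrary special lifts. For $m=2$, conjugate the two roots into $S$ and use Lemma 6.3(a).

For $m\ge3$ we follow Tits [Ti]. Write the two sides as $x_\sigma y$ and $yx'$, with $x'\in\{x_\sigma,x_\tau\}$. Their quotient $x_\sigma\cdot yx'^{-1}y^{-1}$ is a product of two special lifts of $\sigma$, so it lies in $T_\sigma$. By symmetry it lies in $T_\tau$.

It remains to see that $T_\sigma\cap T_\tau=1$. Let $L=\mathrm{Hom}(\mathbb Z/2^\infty,T)$, and let $v_\sigma\in L$ generate the $(-1)$-eigenlattice of $\sigma$. Write $(\sigma-1)v_\tau=\alpha v_\sigma$ and $(\tau-1)v_\sigma=\beta v_\tau$. Then $\alpha\beta=4\cos^2(\pi/m)\in\{1,2,3\}$. If $T_\sigma\cap T_\tau\ne1$, then $v_\sigma\equiv v_\tau$ modulo $2L$. This makes both $\alpha$ and $\beta$ even, which is impossible.

Now consider the group generated by $T$ and symbols $x_1,\dots,x_n$, subject to the action on $T$, the relations $x_i^2=h_{\sigma_i}$, and the braid relations. Modulo $T$ it is $W_0$. So it maps isomorphically onto $\langle T,x_{\sigma_1},\dots,x_{\sigma_n}\rangle$. Every reflection is $W_0$-conjugate to some $\sigma_i$, so this group is $N_0$ and the presentation determines every $K_\sigma$. ∎

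Define coroots by $b_\sigma=v_\sigma$ if $h_\sigma\ne1$ and $b_\sigma=2v_\sigma$ if $h_\sigma=1$. Then $(W_0,L,\{\mathbb Z_2b_\sigma\})$ is a $\mathbb Z_2$-root datum. Let $Y=G\times DI(4)^s$ realize it.

Every reflection of $Y$ comes from a root of $\mathcal F_Y$, up to conjugacy, and $\mathcal F_Y$ has the same elements $h_\sigma=b_\sigma(-1)$ as $\mathcal F$. Indeed, in a compact connected Lie group, $\langle t,x\rangle$ is toral exactly when $x\in C_G(t)^\circ$, so $C_\sigma$ is the kernel of the usual root. In $DI(4)$, every reflection acts nontrivially on $T[2]$, which forces $h_\sigma\ne1$.

By Lemma 6.4, we may therefore identify $\mathcal F_Y$ with a system $\mathcal F_0$ over $S_0=S\cap N_0$ such that
$$N_{\mathcal F_0}(T)=\mathcal F_{S_0}(N_0)\subseteq\mathcal F.$$
The systems $\mathcal F_0$ and $\mathcal F$ have the same roots, kernels and groups $K_\sigma$.

**Lemma 6.5.** *$\mathcal F_0\subseteq\mathcal F$, and $\mathcal F_0$ is invariant under $N_N(S_0)$.*

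*Proof.* For the inclusion, by Theorem 4.3 and §6.1, it suffices to show that the two systems define the same $e_\sigma$ on $C_{S_0}(K_\sigma)$ whenever $h_\sigma=1$.

Put $M=C_{N_0}(K_\sigma)$, so that $M\cap T=A_\sigma$. After conjugating in $N_0$, assume that $S_0\cap M$ is a Sylow subgroup of $M$. The difference of the two homomorphisms vanishes on $A_\sigma$ and is constant on $M$-conjugate elements. By the focal subgroup theorem, it extends to $M/A_\sigma$.

By Steinberg's theorem, $C_{W_0}(T_\sigma)$ is generated by the reflections $\tau\neq\sigma$ commuting with $\sigma$. Their special lifts lie in $M$, because $T_\sigma\cap T_\tau\le\langle h_\sigma\rangle=1$. So these lifts generate $M/A_\sigma$. Each is $M$-conjugate into $S_0$, where the two homomorphisms agree on it by Lemma 6.3. So the difference vanishes.

For $n\in N_N(S_0)$, the conjugate system ${}^n\mathcal F_0\subseteq\mathcal F$ has the same torus normalizer, roots and kernels as $\mathcal F_0$. By Lemma 6.1, its elements $\theta$ agree with those of $\mathcal F_0$ up to inversion and inner automorphisms. Theorem 4.3 gives ${}^n\mathcal F_0=\mathcal F_0$. ∎

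### 6.4. Normality

**Lemma 6.6.** *If $T\le X\le S_0$, every morphism $\nu:X\to S$ has image in $S_0$ and is conjugation by an element of $N$.*

*Proof.* We first show that $\nu(X\cap S_0)=\nu(X)\cap S_0$ for every morphism $\nu$ whose domain $X$ contains $T$. We use downward induction on $|X|$.

By Alperin's theorem, we may assume that $X$ is centric and radical and that $\nu\in\mathrm{Aut}_{\mathcal F}(X)$. Put $D=C_X(T)$. We may also assume $D$ is fully normalized. This is automatic if $X=S$. Otherwise $N_S(D)>X$, and we use (F2) and the induction hypothesis.

An element of $C_S(D)$ normalizing $X$ acts trivially on $D$ and on $X/D$. It therefore lies in $X$, since $X$ is centric and radical. By (F4), $C_S(D)\le X$, so $D$ is centric.

Since $[N_0,C_S(T)]\le T$, the group $N_0$ normalizes $D$, and it embeds in $G_D$ by (F5). By Lemma 6.2, its image is generated by $T$ and all $G_D$-conjugates of roots, so it is normal. The image meets $N_S(D)$ in its Sylow subgroup $S_0$. As $\nu$ is induced by $G_D$, the claim follows.

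Next, $C_S(T)=T\,C_S(N_0)$. Indeed, an element of $C_S(T)$ multiplies each $x_{\sigma_i}$ by an element of $T_{\sigma_i}$ under conjugation. The commutator map $T\to\prod_iT_{\sigma_i}$ is onto, since the hyperplanes are independent.

Now let $T\le X\le S_0$, and choose $\mu:\nu(X)\to S$ with fully centralized image. Both $\mu$ and $\mu\nu$ extend over the centralizers of their domains, and hence over $C_S(T)$. By (F5), both are induced by $N$. ∎

**Proof of Theorem B.** Call a morphism *standard* if it has the form $c_n\phi_0$, with $n\in N_N(S_0)$ and $\phi_0\in\mathcal F_0$. By Lemma 6.5, the standard morphisms form a fusion system over $S_0$.

Let $\mathcal E$ consist of those $\phi:X\to S$ for which both $\phi|_{X\cap S_0}$ and $\phi^{-1}|_{\phi(X)\cap S_0}$ are standard. Lemma 6.6 and the Frattini factorization $N=N_N(S_0)N_0$ show that $\mathcal E$ is a fusion system containing $\mathcal N$.

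Suppose $\phi:P\to S$ is critical, and use the notation of Proposition 4.1. By Corollary 3.3(b) in $\mathcal F_0$, the group $C\langle b\rangle$ is toral in $\mathcal F_0$. So some $\psi\in\mathrm{Hom}_{\mathcal F_0}(P\cap S_0,S_0)$ sends it into $T$. Then $\phi\psi^{-1}\succ\phi$, and so $\phi|_{P\cap S_0}$ is standard. The same argument applies to $\phi^{-1}$. Hence $\phi\in\mathcal E$, a contradiction.

Thus $\mathcal E=\mathcal F$. This shows that $S_0$ is strongly closed, and it gives the invariance and Frattini conditions for $\mathcal F_0$.

For the extension condition, each element of $\mathrm{Aut}_{\mathcal F_0}(S_0)$ is $c_n$ for some $n\in N_{N_0}(S_0)$. It extends to $S_0C_S(S_0)$, with $[n,C_S(S_0)]\le T\cap C_S(S_0)\le Z(S_0)$. So $\mathcal F_0\trianglelefteq\mathcal F$.

Every element of $S_0$ is toral by (F6). Every toral element lies in $S_0$ by strong closure. ∎

**Proof of Theorem A for $p=2$.** Necessity is (F6). Under conditions 1 and 2 we have $S_0=S$, $C_S(T)=T$ and $W_0=W$. So $N=N_0$, and every standard morphism lies in $\mathcal F_0$. Thus $\mathcal F=\mathcal F_0\cong\mathcal F_Y$. ∎

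**Proof of Corollary C.** If $\mathcal F$ is simple and $S$ is infinite, then $\mathcal F=\mathcal F_0$. A central involution of $G$ would generate a proper normal subsystem. So $Z(G)$ is finite of odd order, and may be factored out. Direct factors give normal subsystems, so there is only one simple factor.

Conversely, let $Y$ be one of the listed groups, and let $\mathcal E\trianglelefteq\mathcal F=\mathcal F_Y$ be a normal subsystem over $S_1\ne1$. Then $S_1\cap T$ is nontrivial and $W$-invariant. The kernels $C_\sigma$, $\sigma\in\Sigma$, intersect trivially because $Y$ is centre-free. So $S_1$ contains an element of $A\setminus C$ for some root $R$.

By Lemma 3.1, $S_1$ then contains an element $x\in R\setminus T$, and hence contains $[T,x]=T_R$. Irreducibility of $W$ gives $T\le S_1$, and so $S_1=S$.

Now $\mathrm{Aut}_{\mathcal E}(T)$ is normal of odd index in $W$. As $W$ is generated by involutions, the two are equal. By the extension axiom, each element of $\mathrm{Aut}_{\mathcal F}(S)$ agrees on $T$ with an element of $\mathrm{Aut}_{\mathcal E}(S)$. Since $T$ is centric, they differ by an inner automorphism [BLO2, 2.4]. The Frattini condition gives $\mathcal E=\mathcal F$. ∎
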